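\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\D}{\mathcal D}
\newcommand{\Dir}{\mathsf D}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Int}{Int}

\begin{document}
\title{The equality case of the positive mass theorem with charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

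\begin{abstract}
We determine the three-dimensional asymptotically flat Einstein--Maxwell initial data sets whose mass equals their nonzero total charge: they are the slices of Majumdar--Papapetrou spacetimes. Nothing is assumed about the mean curvature of the slice or the causal character of a Killing field. The matter may carry electric and magnetic charge, and black holes may appear as trapped boundary components or as cylindrical throats. We study the spinor that is present in the equality case, which also gives an element of the kernel of the adjoint of a charged analogue of the modified constraint operator of J.~Corvino and L.-H.~Huang. The main new step is a degree argument showing that the corresponding Killing field is timelike.
\end{abstract}

\maketitle

\section{Introduction}

A geometric inequality in general relativity is usually accompanied by a rigidity statement that singles out the ground states of the theory. For the Positive Mass Theorem these are the slices of Minkowski space and of pp-waves; see \cite{HL1,HiHu,HKLZ}. For the version with charge, due to G.~Gibbons and C.~Hull \cite{GH} and extended to black holes in \cite{GHHP,Her,BC}, the rigidity statement has been established only in special cases.

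Let $(M,g,k)$ be a three-dimensional initial data set with electric and magnetic fields $E,B$, and write $Z=E+iB$. The densities of the non-electromagnetic matter are
\begin{equation}\label{eq:densities}
\begin{gathered}
\mu_m=\tfrac12\big(R_g+(\tr k)^2-|k|^2\big)-|E|^2-|B|^2,\\
J_m=\Div\big(k-(\tr k)g\big)+2E\times B,\qquad \rho=\Div Z .
\end{gathered}
\end{equation}
The \emph{charged dominant energy condition} is
\begin{equation}\label{eq:dec}
\mu_m\ge\sqrt{|J_m|^2+4|\rho|^2}.
\end{equation}
Under this condition the ADM energy $\mathcal E$, the linear momentum $P$ and the complex charge $Q$ satisfy
\begin{equation}\label{eq:ineq}
\mathcal E\ge\sqrt{|P|^2+|Q|^2}.
\end{equation}
All of these relations are invariant under the duality rotations $Z\mapsto e^{i\vartheta}Z$ with $\vartheta$ constant.

The known examples of equality are the following. Let $\Pi=\{x_1,\dots,x_\ell\}\subset\R^3$, $\ell\ge0$. Let $U$ be a smooth positive superharmonic function on $\R^3\setminus\Pi$ that tends to $1$ at infinity, such that $U-c_i/|x-x_i|$ is continuous at $x_i$ for some $c_i>0$. The \emph{Majumdar--Papapetrou spacetime} with potential $U$ is $\R\times(\R^3\setminus\Pi)$ with the metric and Maxwell field
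\begin{equation}\label{eq:MP}
-U^{-2}dT^2+U^2|dx|^2,\qquad F=d(U^{-1})\wedge dT .
\end{equation}
It describes $\ell$ extremal black holes in equilibrium with extremally charged dust. It is called \emph{standard} if $U=1+\sum_i c_i/|x-x_i|$. By a \emph{slice} we mean a spacelike graph $T=f(x)$ over all of $\R^3\setminus\Pi$.

Equality in \eqref{eq:ineq} yields a supercovariantly constant spinor, and hence a causal Killing field. K.~P.~Tod \cite{Tod} showed that where this field is timelike, the metric belongs locally to the Israel--Wilson--Perj\'es family \cite{IW,Per}, in which $U$ is complex. J.~Hartle and S.~Hawking \cite{HH} proposed that the only black holes in that family are those of Majumdar and Papapetrou. P.~Chru\'sciel, H.~Reall and Tod \cite{CRT} proved this, and the rigidity of \eqref{eq:ineq}, under additional hypotheses such as maximality of the slice. M.~Khuri and G.~Weinstein \cite{KW} showed how to remove maximality, provided that a coupled Jang--Dirac system can be solved. For the time-symmetric case see also \cite{Rau}. The general problem is recorded as open in \cite[Section~2.1]{HKLZ}.

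The difficulty is that the Killing field may become null, and no local argument can prevent this. In the Kerr--Newman metric with mass $m=|Q|$ and nonzero angular momentum, it is null on the circle $r=m$ in the equatorial plane, where the metric is perfectly regular. Our main result removes the difficulty. \emph{Admissible} data sets (Definition~\ref{def:adm}) have finitely many ends, each asymptotically flat or a cylindrical throat, and a possibly empty weakly trapped boundary.

\begin{theorem}\label{thm:main}
Let $(M,g,k,E,B)$ be an admissible initial data set satisfying \eqref{eq:dec}, with $Q\ne0$. Then $\mathcal E=\sqrt{|P|^2+|Q|^2}$ if and only if, after a duality rotation, $(\Int M,g,k,E,B)$ is isomorphic to a slice of a Majumdar--Papapetrou spacetime. In that case $M$ has only one asymptotically flat end, and its boundary components and throats correspond bijectively to the points of $\Pi$.
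\end{theorem}

\begin{corollary}\label{cor:vac}
If equality holds in Theorem~\ref{thm:main} and $\Div E=\Div B=0$, then the data set is electrovacuum and the Majumdar--Papapetrou spacetime is standard.
\end{corollary}

The next consequence confirms the proposal of Hartle and Hawking for spacetimes that contain an admissible hypersurface. It also rules out localized deformations to the strict energy condition.

\begin{corollary}\label{cor:susy}
Let $(M,g,k,E,B)$ be admissible and satisfy \eqref{eq:dec}, with $Q\neq0$. Suppose that near infinity in the distinguished end the data are induced from a spacetime with a nontrivial supercovariantly constant spinor. Then, after a duality rotation, $\Int M$ is a Majumdar--Papapetrou slice. In particular, a compactly supported deformation of an admissible Majumdar--Papapetrou slice with $Q\ne0$ that satisfies \eqref{eq:dec} is again such a slice, and \eqref{eq:dec} is nowhere strict for it.
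\end{corollary}

There is a connection with the work of Corvino and Huang \cite{CH}. They added a term to the constraint operator that compensates for the dependence of $|J|_g$ on the metric. The dominant energy condition can then be treated as a fixed convex constraint, and the obstruction to improving it lies in the kernel of the modified adjoint. We define the corresponding operator for \eqref{eq:dec}. In the uncharged equality case \cite{HL1,HL2,HiHu}, the kernel element is obtained from surjectivity and a Lagrange multiplier. We obtain it from a spinor, after observing that Witten's identity \cite{Wit} linearizes to exactly the modified operator (Proposition~\ref{prop:kernel}).

The kernel element is a triple $(N,X,V)$ with $N^2=|X|^2+|V|^2$, and the Killing field is null where the complex function $V$ vanishes. The spinor also provides the three closed one-forms that give Tod's local coordinates. We integrate them to a map $x:M\to\R^3$, defined also where $V=0$. Its Jacobian is $N|V|^2\ge0$ and its degree is one. This allows us to transport the Gauss constraint to $\R^3$ as a distributional equation for $1/\overline V$, which forces $V$ to be real and nowhere zero in the interior. That the absence of Misner strings should make the potential real is an idea of \cite{HH,CRT}.

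\begin{remark}
We do not treat higher dimensions, the case $Q=0$, or ends of arbitrary geometry. Our definition of a throat was not chosen to match the hypotheses on the ends in \cite{CRT}.
\end{remark}

Section~\ref{sec:prelim} introduces the modified constraint map and the identities satisfied by a parallel spinor. Section~\ref{sec:exist} constructs the spinor in the equality case. Section~\ref{sec:map} studies the map $x$, and Section~\ref{sec:proof} completes the proofs. The signs in Witten's identity are verified in Appendix~\ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $M$ is a connected oriented $3$-manifold and all data are smooth. Lower case Latin indices refer to oriented orthonormal frames, and repeated indices are summed. We identify vectors with one-forms and set $\pi=k-(\tr k)g$.

\subsection{Initial data sets}
An end is \emph{asymptotically flat} if it has coordinates in which
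\[
g-\delta=O_2(r^{-q}),\qquad k,Z=O_1(r^{-1-q}),\qquad q>\tfrac12,
\]
and $\mu_m,J_m,\rho$ are integrable. Then $\mathcal E$ is the usual ADM energy, and
\[
P_i=\frac1{8\pi}\lim_{r\to\infty}\int_{S_r}\pi_{ij}\nu_j,\qquad Q=\frac1{4\pi}\lim_{r\to\infty}\int_{S_r}Z_j\nu_j .
\]

An end is a \emph{throat} if it is diffeomorphic to $[0,\infty)\times S^2$ and has the following properties. The metric $g$ is uniformly equivalent to the product metric, the fields $g,k,Z$ are bounded together with all their derivatives, and $\rho=0$. Moreover, the mean curvature $H$ and the trace $\tr_\Sigma k$ of the spheres $\Sigma_s=\{s\}\times S^2$ tend uniformly to zero as $s\to\infty$.

\begin{definition}\label{def:adm}
The data set is \emph{admissible} if the following hold.
\begin{enumerate}
\item $M$ is the union of a compact set and finitely many ends, each asymptotically flat or a throat. One asymptotically flat end is distinguished, and $\mathcal E,P,Q$ refer to it.
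\item Each component $\Sigma$ of $\partial M$ satisfies $H\pm\tr_\Sigma k\le0$ for one choice of sign, where $H=\Div_\Sigma\nu$ and $\nu$ is the unit normal pointing into $M$.
\end{enumerate}
\end{definition}

\subsection{Modified constraint map}
The constraint map $\Phi=(\mu_m,J_m,-2\rho)$ takes values in $\R\times TM\times\C$. We pair it with triples $Y=(N,X,V)$ by
\[
\Phi\cdot Y=\mu_mN+g(J_m,X)-2\re(\overline\rho\,V).
\]
Condition \eqref{eq:dec} says that $\Phi$ lies in the self-dual convex cone
\[
\mathcal C_g=\big\{(N,X,V):N\ge(|X|_g^2+|V|^2)^{1/2}\big\}.
\]
Fix $(g,k,Z)$. For another metric $\gamma$, let $\beta$ be the positive $g$-symmetric endomorphism with $\gamma=g(\beta\,\cdot,\beta\,\cdot)$. Define
\[
\overline\Phi(\gamma,k',Z')=(\mu_m,\beta J_m,-2\rho),
\]
where the densities are those of $(\gamma,k',Z')$. The deformed data satisfy \eqref{eq:dec} exactly when $\overline\Phi$ lies in the fixed cone $\mathcal C_g$. The linearization at $(g,k,Z)$ is
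\[
D\overline\Phi(h,w,z)=D\Phi(h,w,z)+(0,\tfrac12h\cdot J_m,0),
\]
and the last term is the correction introduced in \cite{CH}.

We say that $Y$ is in the kernel of $D\overline\Phi^*$ if $\int D\overline\Phi(h,w,z)\cdot Y\,dv=0$ for all compactly supported $(h,w,z)$. Varying only $k$, and then only $Z$, and integrating by parts in \eqref{eq:densities}, we see that such a $Y$ satisfies
\begin{align}
\nabla_iX_j+\nabla_jX_i&=-2Nk_{ij},\label{eq:killing}\\
\nabla V&=NZ+iZ\times X.\label{eq:dV}
\end{align}

\subsection{Kernel of the adjoint operator}
Fix a spin structure and let $S$ be the rank two spinor bundle. Its Hermitian product is antilinear in the first argument. We use Hermitian Clifford multiplication, so $\sigma_i\sigma_j=\delta_{ij}+i\epsilon_{ijl}\sigma_l$. For a complex vector $v$ put $\sigma(v)=v_i\sigma_i$, and put $K_i=k_{ij}\sigma_j$. Let $\tau_1,\tau_2,\tau_3$ be the Pauli matrices on $\C^2$.

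On sections $\psi=(a,b)$ of $S\oplus S=S\otimes\C^2$, define the connection
\begin{equation}\label{eq:conn}
\D_i\psi=\Big(\nabla_ia+\tfrac12K_ia-\tfrac12\sigma(Z)\sigma_ib,\ \ \nabla_ib-\tfrac12K_ib-\tfrac12\sigma(\overline Z)\sigma_ia\Big)
\end{equation}
and the Dirac operator $\Dir=\sigma_i\D_i$. The connection $\D$ is the restriction to $M$ of the supercovariant derivative of \cite{GH}. We call $\psi$ \emph{parallel} if $\D\psi=0$. A nontrivial parallel spinor vanishes nowhere.

To any $\psi$ we associate the triple $Y_\psi=(N,X,V)$ given by
\[
N=|a|^2+|b|^2,\qquad X_i=\langle a,\sigma_ia\rangle-\langle b,\sigma_ib\rangle,\qquad V=2\langle b,a\rangle .
\]
At each point, $\psi\mapsto Y_\psi$ maps onto the boundary $N^2=|X|^2+|V|^2$ of $\mathcal C_g$. With $\mathcal W_i=\re\langle\psi,\D_i\psi-\sigma_i\Dir\psi\rangle$, Witten's identity with charge \cite{GH,GHHP} reads
\begin{equation}\label{eq:witten}
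\Div\mathcal W=|\D\psi|^2-|\Dir\psi|^2+\tfrac12\,\Phi\cdot Y_\psi .
\end{equation}
It holds for arbitrary data; see Appendix~\ref{sec:app}.

\begin{proposition}\label{prop:kernel}
If $\psi$ is parallel, then $\Phi\cdot Y_\psi=0$ and $Y_\psi$ is in the kernel of $D\overline\Phi^*$. In particular, \eqref{eq:killing} and \eqref{eq:dV} hold.
\end{proposition}

\begin{proof}
The first claim follows from \eqref{eq:witten}, since $\mathcal W=0$.

Let $(g_\epsilon,k_\epsilon,Z_\epsilon)$ be a compactly supported variation. Identify the spinor bundles by lifting the isometries $\beta_\epsilon^{-1}$ to the spin frames, as in \cite{BG}, and keep $\psi$ fixed. Then $N$ and $V$ do not change, while $X$ becomes $\beta_\epsilon^{-1}X$. Thus the last term of \eqref{eq:witten} becomes $\frac12\overline\Phi(g_\epsilon,k_\epsilon,Z_\epsilon)\cdot Y_\psi$.

Now $\D_\epsilon\psi=O(\epsilon)$, and $\mathcal W_\epsilon=0$ outside the support of the variation. Integrating \eqref{eq:witten} gives
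\[
\int\overline\Phi(g_\epsilon,k_\epsilon,Z_\epsilon)\cdot Y_\psi\,dv_{g_\epsilon}=O(\epsilon^2).
\]
Differentiate at $\epsilon=0$. The variation of the volume form does not contribute, because $\Phi\cdot Y_\psi=0$.
\end{proof}

\subsection{Further bilinears}
The bundle $S$ has a parallel antilinear map $\mathsf j$ with
\[
\mathsf j^2=-1,\qquad \mathsf j\sigma_i=-\sigma_i\mathsf j,\qquad\langle\mathsf ju,\mathsf ju'\rangle=\langle u',u\rangle .
\]
Regard $\ba=(a,\mathsf jb)$ and $\bb=(b,\mathsf ja)$ as linear maps $\C^2\to S$. Then
\[
\bb^\dagger\ba=\tfrac12V\,I,\qquad \tr(\ba^\dagger\ba)=N,\qquad|\det\ba|=\tfrac12|V| .
\]
The form $\langle u,\sigma_i\mathsf ju'\rangle$ is symmetric in $u,u'$. Hence there are real one-forms $\alpha^1,\alpha^2,\alpha^3$ such that
\begin{equation}\label{eq:alpha}
\ba^\dagger\sigma_i\ba=\tfrac12(X_i+\alpha^A_i\tau_A),\qquad \bb^\dagger\sigma_i\bb=\tfrac12(-X_i+\alpha^A_i\tau_A).
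\end{equation}
We also define the complex vector fields $\Theta^A_i=\tr(\tau_A\bb^\dagger\sigma_i\ba)$. Identities of the following kind go back to \cite{Tod}. What matters for us is that they hold at the zeros of $V$ as well.

\begin{lemma}\label{lem:bil}
If $\psi$ is parallel, then the forms $\alpha^A$ are closed, and
\begin{gather}
\curl X=-2\im(\overline VZ),\label{eq:curl}\\
\sum_A\alpha^A\otimes\alpha^A=|V|^2g+X\otimes X,\qquad\alpha^1\wedge\alpha^2\wedge\alpha^3=N|V|^2\,dv,\label{eq:metric}\\
\Div\Theta^A=-\alpha^A(Z),\qquad\alpha^A(\Theta^B)+\alpha^B(\Theta^A)=2NV\delta^{AB}.\label{eq:theta}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:conn} and the properties of $\mathsf j$,
\[
\nabla_i\ba=-\tfrac12K_i\ba+\tfrac12\sigma(Z)\sigma_i\bb,\qquad\nabla_i\bb=\tfrac12K_i\bb+\tfrac12\sigma(\overline Z)\sigma_i\ba .
\]
Therefore $\nabla_i(\ba^\dagger\sigma_j\ba+\bb^\dagger\sigma_j\bb)$ equals
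\[
k_{ij}(\bb^\dagger\bb-\ba^\dagger\ba)+\tfrac12\big[\ba^\dagger\big(\sigma_j\sigma(Z)\sigma_i+\sigma_i\sigma(Z)\sigma_j\big)\bb+\text{adjoint}\big].
\]
This is symmetric in $i,j$, so $d\alpha^A=0$. Similarly,
\[
\nabla_iX_j=-Nk_{ij}+\re\big\langle a,\big(\sigma_j\sigma(Z)\sigma_i-\sigma_i\sigma(Z)\sigma_j\big)b\big\rangle=-Nk_{ij}-\epsilon_{ijl}\im(\overline VZ_l),
\]
which gives \eqref{eq:curl}.

Taking determinants in \eqref{eq:alpha} gives $-|V|^2|v|^2=g(X,v)^2-\sum_A\alpha^A(v)^2$ for real $v$. This is the first identity in \eqref{eq:metric}. It shows that $\alpha$ has singular values $|V|,|V|,N$, which gives the second identity up to sign. In a spin frame, $\alpha$ is a continuous function of $\ba$. It is invertible on the connected set $\{\det\ba\neq0\}$ and orientation preserving at $\ba=I$. So the sign is positive.

Since $\sigma_iK_i=K_i\sigma_i$ and $\sigma_i\sigma(Z)\sigma_i=-\sigma(Z)$, we have
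\[
\nabla_i(\bb^\dagger\sigma_i\ba)=-\tfrac12\big(\ba^\dagger\sigma(Z)\ba+\bb^\dagger\sigma(Z)\bb\big)=-\tfrac12\alpha^A(Z)\tau_A .
\]
This is the first identity in \eqref{eq:theta}. For the second, apply
\[
\tr(\sigma_iG)\tr(\sigma_iG')=2\tr(GG')-\tr G\tr G'
\]
to $G=\ba\tau_A\bb^\dagger$, which is traceless, and $G'=\ba\tau_B\ba^\dagger$. The result is $\alpha^B(\Theta^A)=V\tr(\tau_A\tau_B\ba^\dagger\ba)$. Now symmetrize in $A,B$.
\end{proof}

\section{Existence of a parallel spinor}\label{sec:exist}

In this section the data set is admissible and satisfies \eqref{eq:dec}. The operator $\Dir$ is not formally self-adjoint. Its adjoint is conjugate, up to sign, to the operator of $(g,k,-E,B)$, and these data need not satisfy \eqref{eq:dec}. We therefore prove surjectivity by the method of continuity.

For $t\in[0,1]$, let $\D^t$ and $\Dir^t$ be the operators of $(g,k,tZ)$. These data satisfy \eqref{eq:dec} by convexity of the cone, since
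\begin{equation}\label{eq:convex}
\Phi(g,k,tZ)=(\mu_m,J_m,-2t\rho)+(1-t^2)\big(|E|^2+|B|^2,-2E\times B,0\big).
\end{equation}

\subsection{An estimate on throats}

\begin{lemma}\label{lem:throat}
For each throat $\mathcal T$ there are $s_1$ and $C$ such that, for all $t\in[0,1]$ and $\varphi\in H^1(\mathcal T)$,
\[
\|\varphi\|_{L^2(\mathcal T)}\le C\big(\|\D^t\varphi\|_{L^2(\mathcal T)}+\|\varphi\|_{L^2(\{s\le s_1\})}\big).
\]
\end{lemma}

\begin{proof}
Write $A_s=[s,s+1]\times S^2$. Let $\mathcal X$ be the set of data on $\R\times S^2$ that are $C^\infty_{\rm loc}$ limits of translates of $(g,k,t_jZ)$ by $s_j\to\infty$, with $t_j\in[0,1]$. This set is compact and translation invariant. For each of its elements, $H=\tr_\Sigma k=0$ on every $\Sigma_s$.

\emph{Step 1. For data in $\mathcal X$, a nontrivial parallel spinor on $A_s$ cannot have $V\equiv0$.} Suppose that it does. By \eqref{eq:curl} and \eqref{eq:killing}, $X=\nabla u$ with $\nabla^2u=-Nk$. On a cross-section $\Sigma$ in the interior of $A_s$,
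\[
\Delta_\Sigma u=-N\tr_\Sigma k-H\,\partial_\nu u=0 .
\]
So $u$ is constant on $\Sigma$, and $X$ is a nowhere vanishing normal field there.

By \eqref{eq:metric}, $\alpha^A=e^AX$ for a smooth map $e$ into the unit sphere of $\R^3$. Since $\alpha^A$ and $X$ are closed, $de^A\wedge X=0$. Hence $e$ is constant on $\Sigma$. Choose a unit vector $\xi\in\C^2$ with $e^A\tau_A\xi=\xi$, and put $a_0=\ba\xi$. By \eqref{eq:alpha}, $\langle a_0,\sigma_ia_0\rangle=X_i$ on $\Sigma$. For any spinor $a_0$, the vector $\re\langle\mathsf ja_0,\sigma_ia_0\rangle$ is orthogonal to $\langle a_0,\sigma_ia_0\rangle$ and has the same length. We have produced a nowhere vanishing tangent field on $S^2$, a contradiction.

\emph{Step 2. There is an integer $L$ such that, for data in $\mathcal X$, every parallel spinor $\varphi$ on $[-L,L+1]\times S^2$ satisfies}
\begin{equation}\label{eq:three}
\|\varphi\|^2_{L^2(A_0)}\le\tfrac18\big(\|\varphi\|^2_{L^2(A_{-L})}+\|\varphi\|^2_{L^2(A_L)}\big).
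\end{equation}
Put $n_s=\sup_{A_s}N$. Since $\varphi$ is parallel, $n_s$ is uniformly comparable to $\|\varphi\|^2_{L^2(A_s)}$. By Step 1 and compactness, $\int_{A_s}N|V|^2\ge c\,n_s^3$ with a uniform $c>0$.

Write $\alpha^1=dx^1$ and set $v(s)=\int_{\Sigma_s}x^1\alpha^2\wedge\alpha^3$. This does not change when a constant is added to $x^1$, and the operator norm of $\alpha$ is $N$. Therefore $|v(s)|$ and $|v(s+1)|$ are at most $Cn_s^3$. Orient the spheres so that Stokes' theorem and \eqref{eq:metric} give
\[
v(s+1)-v(s)=\int_{A_s}N|V|^2\ge c\,n_s^3\ge c'\max\{|v(s)|,|v(s+1)|\}.
\]
Either $v(1)\ge\frac c2n_0^3$ or $v(0)\le-\frac c2n_0^3$. In the first case $v(L)\ge(1+c')^{L-1}\frac c2n_0^3$. In the second case $-v(-L)\ge(1+c')^L\frac c2n_0^3$. Thus $\max\{n_L,n_{-L}\}^3\ge c''(1+c')^Ln_0^3$, and \eqref{eq:three} holds for large $L$.

\emph{Step 3.} Let $\hat A_s=[s-L,s+L+1]\times S^2$. We claim that there are $s_0$ and $C$ such that, for $s\ge s_0$ and all $t,\varphi$,
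\[
\|\varphi\|^2_{L^2(A_s)}\le\tfrac14\big(\|\varphi\|^2_{L^2(A_{s-L})}+\|\varphi\|^2_{L^2(A_{s+L})}\big)+C\|\D^t\varphi\|^2_{L^2(\hat A_s)}.
\]
Otherwise there are counterexamples $\varphi_j$ with $s_j\to\infty$, $\|\varphi_j\|_{L^2(\hat A_{s_j})}=1$ and $\|\D^{t_j}\varphi_j\|_{L^2(\hat A_{s_j})}\to0$. Their translates are bounded in $H^1$. A subsequence converges in $L^2$ to a nontrivial parallel spinor for an element of $\mathcal X$, and the limit violates \eqref{eq:three}. This proves the claim. Summing over the integers $s\ge s_0$ proves the lemma.
\end{proof}

\subsection{The Dirac equation}
On a boundary component with $H\pm\tr_\Sigma k\le0$, we impose the condition of \cite{GHHP},
\begin{equation}\label{eq:bc}
\sigma(\nu)\tau_3\psi=\pm\psi .
\end{equation}
It implies $X=\pm N\nu$ and $V=0$ on $\partial M$.

Let $0<w\le1$ be a weight equal to $1/r$ far out in the asymptotically flat ends and to $1$ on the throats. Let $\mathcal H$ be the completion of the smooth compactly supported spinors satisfying \eqref{eq:bc} in the norm $\|\nabla\varphi\|_{L^2}+\|w\varphi\|_{L^2}$.

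Let $\psi_0$ be supported in the distinguished end and equal near infinity to a constant $\psi_\infty$ in an asymptotically Cartesian spin frame. Write $(N_\infty,X_\infty,V_\infty)$ for the triple of $\psi_\infty$. For $\psi\in\psi_0+\mathcal H$, integration of \eqref{eq:witten} gives the mass formula
\begin{equation}\label{eq:mass}
\begin{split}
4\pi\big(\mathcal EN_\infty+P\cdot X_\infty-\re(\overline QV_\infty)\big)={}&\int_M\big(|\D\psi|^2-|\Dir\psi|^2+\tfrac12\Phi\cdot Y_\psi\big)\\
&-\tfrac12\int_{\partial M}(H\pm\tr_\Sigma k)N .
\end{split}
\end{equation}
For compactly supported $\psi-\psi_0$ this is the usual computation \cite{GHHP,Her,BC}, recalled in Appendix~\ref{sec:app}. The general case follows because the right side is continuous on $\psi_0+\mathcal H$.

On an asymptotically flat end, a parallel spinor satisfies $|\partial\psi|\le Cr^{-1-q}|\psi|$. Integration along rays and spheres gives
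\begin{equation}\label{eq:limit}
\psi=\psi_\infty+O_1(r^{-q}),\qquad\text{with }\psi_\infty\neq0\text{ unless }\psi\equiv0 .
\end{equation}
In particular $\psi/r\notin L^2$ on the end unless $\psi\equiv0$.

\begin{proposition}\label{prop:iso}
The operator $\Dir:\mathcal H\to L^2$ is an isomorphism. The same is true after twisting with a flat Hermitian line bundle.
\end{proposition}

\begin{proof}
By \eqref{eq:convex} and \eqref{eq:mass} with $\psi_0=0$, we have $\|\D^t\varphi\|_{L^2}\le\|\Dir^t\varphi\|_{L^2}$ for $\varphi\in\mathcal H$. Hardy's inequality on the asymptotically flat ends and Lemma~\ref{lem:throat} on the throats give a compact set $\mathcal K$ such that
\[
\|\varphi\|_{\mathcal H}\le C\big(\|\D^t\varphi\|_{L^2}+\|\varphi\|_{L^2(\mathcal K)}\big)\qquad\text{for all }t\in[0,1].
\]
The last term can be dropped. If not, Rellich's theorem would give a nontrivial $\D^t$-parallel spinor in $\mathcal H$ for some $t$, contrary to \eqref{eq:limit}. Thus $\|\varphi\|_{\mathcal H}\le C\|\Dir^t\varphi\|_{L^2}$, uniformly in $t$.

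The operators $\Dir^t:\mathcal H\to L^2$ depend continuously on $t$. So it suffices to show that $\Dir^0=\sigma_i\nabla_i+\frac12(\tr k)\tau_3$ is onto. Its range is closed. Let $\chi\in L^2$ be orthogonal to the range. The formal adjoint is $-\tau_1\Dir^0\tau_1$, and the adjoint boundary condition is \eqref{eq:bc} with the opposite sign. Hence $\tau_1\chi$ is a weak solution of $\Dir^0(\tau_1\chi)=0$ with the boundary condition \eqref{eq:bc}. This boundary value problem is elliptic \cite{BC} and the geometry is bounded, so $\tau_1\chi\in H^1$. Therefore $\tau_1\chi\in\mathcal H$, and the estimate gives $\chi=0$.

A flat Hermitian line bundle does not affect \eqref{eq:witten}, and it is trivial on each end. So the same proof applies to the twisted operator.
\end{proof}

Since $\Dir\psi_0\in L^2$, there is for each $\psi_\infty$ a solution $\psi\in\psi_0+\mathcal H$ of $\Dir\psi=0$. Then \eqref{eq:mass} yields \eqref{eq:ineq}.

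\subsection{The equality case}
From here until Section~\ref{sec:converse}, we assume that equality holds in \eqref{eq:ineq} with $Q\ne0$. After a duality rotation, $Q>0$.

\begin{proposition}\label{prop:spinor}
There is a parallel spinor $\psi$ that satisfies \eqref{eq:bc}, is square integrable on the throats, and has $V\to1$ in the distinguished end. It satisfies
\begin{equation}\label{eq:slack}
\rho=\lambda NV,\qquad\text{where }\lambda=\frac{\mu_m}{2N^2}\ge0 .
\end{equation}
Moreover, $M$ has no other asymptotically flat end, and $H^1(M;\R)=0$.
\end{proposition}

\begin{proof}
Choose $\psi_\infty$ with $(N_\infty,X_\infty,V_\infty)=(\mathcal E,-P,Q)/Q$. The left side of \eqref{eq:mass} vanishes, so the solution $\psi\in\psi_0+\mathcal H$ of $\Dir\psi=0$ is parallel. By \eqref{eq:limit}, it converges to $\psi_\infty$ and there is no other asymptotically flat end.

Both $\Phi$ and $Y_\psi$ lie in $\mathcal C_g$, and $\Phi\cdot Y_\psi=0$. Equality in the Cauchy--Schwarz inequality gives $(J_m,-2\rho)=-\mu_m(X,V)/N$, which contains \eqref{eq:slack}.

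Let $\mathcal L$ be a flat Hermitian line bundle, trivialized on the distinguished end. The same argument gives a parallel section $\psi'$ of $(S\oplus S)\otimes\mathcal L$ with limit $\psi_\infty$. By \eqref{eq:limit}, $\psi'=\psi$ on the end. Transporting both around a loop based there shows that the holonomy of $\mathcal L$ is trivial. Thus $\mathrm{Hom}(\pi_1(M),U(1))$ is trivial, and so $H^1(M;\R)=0$.
\end{proof}

\section{The map to Euclidean space}\label{sec:map}

By Proposition~\ref{prop:spinor}, there is a smooth map $x:M\to\R^3$ with $dx^A=\alpha^A$. Set
\[
M_0=\{V\ne0\}\subset\Int M,\qquad\Omega=x(M_0).
\]
By \eqref{eq:metric}, $M_0$ is exactly the set where $x$ is a local diffeomorphism. In particular $\Omega$ is open.

\subsection{The degree}

\begin{lemma}\label{lem:degree}
The map $x$ is constant on each component of $\partial M$ and has a limit along each throat. Let $\Pi_0$ be the finite set of these values. Then $x$ is proper over $\R^3\setminus\Pi_0$ and injective on $M_0$, and $\R^3\setminus\Omega$ has measure zero.
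\end{lemma}

\begin{proof}
On $\partial M$ we have $V=0$ and $X$ is normal. So $dx$ vanishes on $T\partial M$ by \eqref{eq:metric}. On a throat,
\[
\sum_{s\in\mathbb N}\sup_{A_s}N\le C\int N<\infty .
\]
Hence $N\to0$ along the throat, and $x$ has a limit because $|dx|\le\sqrt3\,N$.

On the asymptotically flat end, with coordinates $y$, we have $x=\Lambda y+o(|y|)$ by \eqref{eq:limit}. Here $\Lambda$ is linear. It is invertible and orientation preserving by \eqref{eq:metric}, since $V_\infty=1$. Elsewhere $x$ is bounded.

It follows that $x$ is proper over the connected set $\R^3\setminus\Pi_0$. Its degree there, computed at a distant point, is one. The Jacobian is nonnegative, so every regular value outside $\Pi_0$ has exactly one preimage, and this preimage lies in $M_0$. By Sard's theorem, $\Omega$ has full measure. If two points of $M_0$ had the same image, then an open set of values would have at least two preimages, which is impossible.
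\end{proof}

\subsection{The potential}
Using $x$ to identify $M_0$ with $\Omega$, we regard $U=1/\overline V$ and $\lambda$ as functions defined almost everywhere on $\R^3$.

\begin{proposition}\label{prop:potential}
There are a subset $\Pi=\{x_1,\dots,x_\ell\}$ of $\Pi_0$ and nonzero complex numbers $c_i$ such that $U-\sum_ic_i/|x-x_i|$ extends continuously to $\R^3$. Moreover:
\begin{enumerate}
\item $\Omega=\R^3\setminus\Pi$, and $\Delta U=-\lambda U$ on $\Omega$;
\item $x$ maps $\overline{M_0}\setminus M_0$ into $\Pi$.
\end{enumerate}
\end{proposition}

\begin{proof}
The preimage of a bounded set $G\subset\R^3$ is contained in the union of a compact set and the throats. By \eqref{eq:metric},
\[
\int_G|U|^2dx=\int_{x^{-1}(G)\cap M_0}N\,dv<\infty .
\]
By \eqref{eq:slack}, $\lambda=0$ on the part of $M_0$ in the throats. Hence $U\in L^2_{\rm loc}(\R^3)$ and $\lambda\in L^\infty_{\rm loc}(\R^3)$.

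Let $\zeta\in C_c^\infty(\R^3\setminus\Pi_0)$. Then $\zeta\circ x$ has compact support in $\Int M$. By \eqref{eq:theta}, on all of $M$,
\[
\Div\big((\partial_A\zeta\circ x)\,\Theta^A\big)=NV\,(\Delta\zeta)\circ x-Z(\zeta\circ x).
\]
Integrate over $M$, and use $\Div Z=\rho$ and \eqref{eq:slack}. This gives
\[
\int_MNV\big((\Delta\zeta)\circ x+\lambda\,\zeta\circ x\big)\,dv=0 .
\]
The integrand vanishes outside $M_0$, and $NV\,dv=U\,dx$ on $M_0$. Thus the distribution $\Delta U+\lambda U$ on $\R^3$ is supported in $\Pi_0$.

This distribution belongs to $H^{-2}_{\rm loc}(\R^3)$. No nonzero combination of derivatives of positive order of a point mass does. So it equals $-4\pi\sum_ic_i\delta_{x_i}$, and we let $\Pi$ consist of the points with $c_i\ne0$. The Laplacian of $U-\sum_ic_i/|x-x_i|$ is $-\lambda U\in L^2_{\rm loc}$. This function therefore lies in $H^2_{\rm loc}(\R^3)$ and is continuous. Since $U$ is smooth on $\Omega$, the sets $\Omega$ and $\Pi$ are disjoint.

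Let $y\notin\Pi$, and choose $p_j\in M_0$ with $x(p_j)\to y$. The numbers $|V(p_j)|=1/|U(x(p_j))|$ are bounded away from zero. So no subsequence of $p_j$ escapes along a throat, where $|V|\le N\to0$. Nor can a subsequence escape in the asymptotically flat end, where $|x|\to\infty$. A limit point lies in $M_0$ and is mapped to $y$. This proves (1).

If $p_j\in M_0$ converges to a point $p\notin M_0$, then $|U(x(p_j))|\to\infty$. Hence $x(p)\in\Pi$, which proves (2).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{The phase and the null set}
On $M_0$, define the one-form $\omega=|V|^{-2}X$.

\begin{lemma}\label{lem:phase}
The function $V$ is real and positive on $M_0$, and $d\omega=0$.
\end{lemma}

\begin{proof}
The set $M_0\cong\R^3\setminus\Pi$ is simply connected. So $\theta=\arg V=\arg U$ is a smooth real function on it, which we normalize to tend to $0$ at infinity. By Proposition~\ref{prop:potential}, $\theta$ has a finite limit at each point of $\Pi$.

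Write $\overline VZ=u+iu'$ with real vector fields $u,u'$. Equations \eqref{eq:dV} and \eqref{eq:curl} become
\[
\nabla|V|^2=2(Nu-u'\times X),\qquad|V|^2\nabla\theta=Nu'+u\times X,\qquad\curl X=-2u' .
\]
Using $N^2=|V|^2+|X|^2$, we obtain
\begin{equation}\label{eq:twist}
\begin{split}
\curl\omega&=-2|V|^{-4}\big(N^2u'+Nu\times X-g(u',X)X\big)\\
&=-2N|V|^{-2}\big(\nabla\theta-N^{-2}g(X,\nabla\theta)X\big).
\end{split}
\end{equation}
Since $|X|<N$ on $M_0$, it follows that $g(\curl\omega,\nabla\theta)<0$ wherever $\nabla\theta\ne0$.

Suppose that $\theta$ is not constant. By Sard's theorem, it attains a regular value different from its limits at infinity and at the points of $\Pi$. The corresponding level set is a nonempty closed oriented surface in $M_0$. The flux of $\curl\omega$ through it is negative, contrary to Stokes' theorem. Hence $\theta\equiv0$, and \eqref{eq:twist} gives $d\omega=0$.
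\end{proof}

\begin{lemma}\label{lem:null}
We have $M_0=\Int M$.
\end{lemma}

\begin{proof}
Suppose not. Then there is a small geodesic ball $G\subset M_0$ whose boundary contains a point $p\in\Int M$ with $V(p)=0$. By Proposition~\ref{prop:potential}, $x(p)=x_i\in\Pi$, and $U\le C/|x-x_i|$ near $x_i$.

By Lemma~\ref{lem:phase}, $V$ is a smooth nonnegative function on $M$, so it vanishes to second order at $p$. For $p'\in G$ near $p$, we conclude that
\[
|x(p')-x(p)|\le CV(p')\le C'\operatorname{dist}(p,p')^2 .
\]
Thus $dx_p$ vanishes on an open half-space of directions, and so $dx_p=0$. But $dx_p$ has operator norm $N(p)>0$, a contradiction.
\end{proof}

\subsection{The embedding}
By Lemma~\ref{lem:null} and Proposition~\ref{prop:potential}, $x$ is a diffeomorphism from $\Int M$ onto $\R^3\setminus\Pi$. It matches the ends of these manifolds, so the points of $\Pi$ correspond bijectively to the boundary components and throats. The function $U=1/V$ is positive and superharmonic, it tends to $1$ at infinity, and the $c_i$ are positive. It therefore defines a spacetime \eqref{eq:MP}.

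By Lemma~\ref{lem:phase}, $\omega=-df$ for some function $f$. Embed $\Int M$ as the graph $T=f$. By \eqref{eq:metric}, the induced metric is
\[
U^2|dx|^2-U^{-2}df^2=V^{-2}(V^2g+X\otimes X)-V^{-2}X\otimes X=g .
\]
The tangential part of $\partial_T$ is $-V^2df=X$, and $\partial_T$ has squared length $-V^2$. Hence $\partial_T=N\mathbf n+X$, where $\mathbf n$ is the future unit normal. Since $\partial_T$ is a Killing field, the second fundamental form $k'=\nabla\mathbf n$ of the graph satisfies \eqref{eq:killing}. Thus $k'=k$.

Let $E'=F(\cdot,\mathbf n)$ and $B'=*(F|_{TM})$ be the induced fields. The relations $F(\cdot,\partial_T)=dV$ and $\partial_T^\flat\wedge F=0$ give
\[
NE'-B'\times X=\nabla V,\qquad NB'+E'\times X=0 .
\]
So $Z'=E'+iB'$ satisfies \eqref{eq:dV}. The linear map $Z\mapsto NZ+iZ\times X$ has eigenvalues $N$ and $N\pm|X|$, which are all positive. Hence $Z'=Z$. This proves that equality implies the conclusion of Theorem~\ref{thm:main}.

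\subsection{The converse and the corollaries}\label{sec:converse}
Let the data set be admissible and satisfy \eqref{eq:dec}. Suppose that a nontrivial parallel spinor $\psi$ is defined near infinity in the distinguished end. Multiply it by a cutoff function supported in that region and equal to $1$ near infinity. By \eqref{eq:limit}, the product lies in $\psi_0+\mathcal H$ for some $\psi_\infty\neq0$.

The vector field $\mathcal W$ of this product has compact support in $\Int M$. So the right side of \eqref{eq:mass} vanishes by \eqref{eq:witten}. Therefore
\[
\mathcal EN_\infty=-P\cdot X_\infty+\re(\overline QV_\infty)\le N_\infty\sqrt{|P|^2+|Q|^2},
\]
and equality holds in \eqref{eq:ineq}.

Majumdar--Papapetrou spacetimes, with or without dust, carry supercovariantly constant spinors \cite{GH,Tod}, and these restrict to parallel spinors on every slice. This completes the proof of Theorem~\ref{thm:main}. The same argument proves Corollary~\ref{cor:susy}. For its last assertion, note that $\Phi\cdot Y_\psi=0$ with $N>0$ prevents \eqref{eq:dec} from being strict at any point.

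Finally, suppose that equality holds and $\rho\equiv0$. Then $\lambda\equiv0$ by \eqref{eq:slack} and Lemma~\ref{lem:null}. So $\mu_m=0$, and $J_m=0$ by \eqref{eq:dec}. The function $U-\sum_ic_i/|x-x_i|$ is harmonic on $\R^3$ and tends to $1$, so it is identically $1$. This proves Corollary~\ref{cor:vac}.\qed

\appendix
\section{Witten's identity with charge}\label{sec:app}

We verify \eqref{eq:witten} and \eqref{eq:mass} in our conventions. Put
\[
\mathcal F_i=E_i\tau_1-B_i\tau_2,\qquad\mathcal F=\sigma_i\mathcal F_i,\qquad\sigma_{ij}=\tfrac12[\sigma_i,\sigma_j].
\]
Then $\D_i=\nabla_i+\Gamma_i$ with $\Gamma_i=\frac12K_i\tau_3-\frac12\mathcal F\sigma_i$, and $\mathcal W_i=-\re\langle\psi,\sigma_{ij}\D_j\psi\rangle$. The Clifford relations give
\begin{gather*}
\Gamma_i^\dagger\sigma_{ij}+\sigma_{ij}\Gamma_i=0,\qquad\sigma_{ij}\Gamma_j=-\tfrac12\pi_{ij}\sigma_j\tau_3+\mathcal F_i,\\
\Gamma_i^\dagger\sigma_{ij}\Gamma_j=\tfrac14\big((\tr k)^2-|k|^2\big)-\tfrac12\big(|E|^2+|B|^2\big)+\sigma(E\times B)\tau_3 .
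\end{gather*}
By the first relation,
\[
\Div\mathcal W=|\D\psi|^2-|\Dir\psi|^2-\re\langle\psi,\sigma_{ij}\D_i\D_j\psi\rangle .
\]
By the Lichnerowicz formula and the three relations,
\begin{align*}
-\sigma_{ij}\D_i\D_j&=\tfrac14R_g-\nabla_i(\sigma_{ij}\Gamma_j)+\Gamma_i^\dagger\sigma_{ij}\Gamma_j\\
&=\tfrac12\big(\mu_m+\sigma(J_m)\tau_3-2(\Div E)\tau_1+2(\Div B)\tau_2\big).
\end{align*}
Since $X_i=\langle\psi,\sigma_i\tau_3\psi\rangle$ and $V=\langle\psi,(\tau_1-i\tau_2)\psi\rangle$, this is \eqref{eq:witten}.

The second relation also gives
\[
\mathcal W_i=-\re\langle\psi,\sigma_{ij}\nabla_j\psi\rangle+\tfrac12\pi_{ij}X_j-\re(\overline Z_iV).
\]
For $\psi=\psi_0$, the flux of the first term through large spheres tends to $4\pi\mathcal EN_\infty$ \cite{Wit,BC}. The fluxes of the other two terms tend to $4\pi P\cdot X_\infty$ and $-4\pi\re(\overline QV_\infty)$.

On $\partial M$, let $e_c$ be a tangential orthonormal frame. The operator $\sigma(\nu)\sigma_c$ anticommutes with $\sigma(\nu)\tau_3$. Differentiating \eqref{eq:bc} therefore gives $\langle\psi,\sigma(\nu)\sigma_c\nabla_c\psi\rangle=\frac12HN$. Since $X=\pm N\nu$, $V=0$ and $\pi(\nu,\nu)=-\tr_\Sigma k$, we find
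\[
\mathcal W(\nu)=-\tfrac12(H\pm\tr_\Sigma k)N .
\]
The outward normal of $M$ is $-\nu$, so the divergence theorem yields \eqref{eq:mass}.

\end{document}
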